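\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ov}{\overline}
\newcommand{\hc}{\widehat{c}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\id}{\mathrm{id}}
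\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Imm}{Im}

\begin{document}
\title[Regulators of canonical extensions: the optimal bound]
{Regulators of canonical extensions:\\ the optimal torsion bound, K\"ahler manifolds, and arbitrary residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex algebraic variety, or a Zariski open subset of a
compact K\"ahler manifold. Let $\rho$ be a local system on the complement of a
normal crossings divisor $D\subset X$, unipotent along $D$ and arbitrary at
infinity. We prove that for $p\geq 2$ the extended Chern--Simons class
$\hc_p(\rho/X)\in H^{2p-1}(X,\C/\Z)$ is killed by the integer $w_p(F)$, where
$F$ is the field of algebraic numbers in the trace field of $\rho$. This bound
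is optimal for every $p$ and every $F$. The classes obey a Galois reciprocity
law and vanish on a congruence cover. For projective $X$ we also remove the
hypothesis of unipotence: a residue formula gives the Chern character, in
rational Deligne cohomology, of every integrable logarithmic connection.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the results}

Let $\ov X$ be a connected compact complex manifold bimeromorphic to a K\"ahler
manifold. Let $U\subset X\subset\ov X$ be nonempty Zariski open subsets such that
$$D:=X-U$$
is a normal crossings divisor in $X$, possibly empty. Every smooth connected
algebraic variety with a normal crossings divisor is of this form. Let
$$\rho:\pi_1(U)\longrightarrow GL_r(\C)$$
have unipotent monodromy around $D$. Nothing is assumed about the monodromy
around $\ov X-X$. Write $(E,\nabla)$ for the flat bundle on $U$ and $\ov E$ for
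its canonical extension to $X$ \cite{De}. Following a suggestion of Deligne, Iyer
and Simpson \cite{IS1,IS2,IS3} attach to it extended regulator classes
$$\hc_p(\rho/X)\in H^{2p-1}(X,\C/\Z),$$
whose definition is recalled in \S\ref{patched}.

Let $\chi:\Aut(\C)\to\widehat\Z^\times$ be the cyclotomic character. For a number
field $F\subset\C$, let $w_p(F)$ be the largest integer $m$ such that
$\chi(\sigma)^p\equiv1 \pmod m$ for all $\sigma\in\Gal(\Qb/F)$. Put
$$F_\rho:=\Q\big(\tr\rho(g):g\in\pi_1(U)\big)\cap\Qb .$$
This is a number field, because $\pi_1(U)$ is finitely generated.

\begin{theorem}\label{main}
Let $p\geq2$.
\begin{itemize}
\item[(a)] The class $\hc_p(\rho/X)$ is torsion, and
$$\hc_p({}^\sigma\!\rho/X)=\chi(\sigma)^p\,\hc_p(\rho/X)\qquad\text{for all }\sigma\in\Aut(\C).$$
\item[(b)] We have $w_p(F_\rho)\cdot\hc_p(\rho/X)=0$.
\item[(c)] Suppose that $\rho$ takes values in $GL_r(A)$ for a finitely generated
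ring $A\subset\C$, and is trivial modulo a maximal ideal of residue
characteristic $\ell$. Then the order of $\hc_p(\rho/X)$ is a power of $\ell$.
If this holds for two different primes $\ell$, then $\hc_p(\rho/X)=0$.
\item[(d)] The bound in {\rm(b)} is optimal. For every number field $F$ there are
a smooth projective $X=U$ and a representation $\rho$ with traces in $F$ such
that $\hc_p(\rho/X)$ has order exactly $w_p(F)$.
\end{itemize}
\end{theorem}

The bound does not involve $X$, $D$ or the rank. The number $w_p(\Q)$ is $2$ for
odd $p$, and is the denominator of $B_p/2p$ for even $p$, where $B_p$ is the
Bernoulli number. So when the traces are rational,
$$24\,\hc_2=0,\qquad 2\,\hc_3=0,\qquad 240\,\hc_4=0,\qquad 2\,\hc_5=0,\qquad 504\,\hc_6=0,\ \ldots$$

\begin{corollary}\label{cor}
{\rm(i)} There is a proper, surjective, generically finite map $f:X'\to X$ from a
complex manifold such that $f^*\hc_p(\rho/X)=0$ for all $p\geq2$.

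{\rm(ii)} If $X$ is projective, then $w_p(F_\rho)\,c_p^{\cD}(\ov E)=0$ in
$H^{2p}_{\cD}(X,\Z(p))$ for $p\geq 2$.
\end{corollary}

Our second theorem makes no assumption on the monodromy. Let $X$ be smooth and
projective, let $D=D_1+\dots+D_k$ have simple normal crossings, and let $V$ be any
vector bundle on $X$ with an integrable connection having logarithmic poles along
$D$. For $I\subset\{1,\dots,k\}$ let $\iota_I:D_I=\bigcap_{i\in I}D_i\to X$ be the
inclusion. The residues along the $D_i$, $i\in I$, commute on $V|_{D_I}$ and
decompose it into generalized eigenbundles $V_{I,a}$, $a\in\C^I$. Fix a
$\Q$--linear map $\tau:\C\to\Q$ with $\tau(1)=1$, and set
\begin{equation}\label{M}
M_{j,q}:=\sum_{|m|=j}\ \sum_{a\in\C^I}\ \prod_{i\in I}\frac{\tau(a_i)^{m_i}}{m_i!}\cdot
\iota_{I*}\Big(\ch_q(V_{I,a})\prod_{i\in I}D_i^{m_i-1}\Big)\in CH^{j+q}(X)_\Q .
\end{equation}
Here $m$ runs over $\Z_{\geq0}^k$ and $I$ denotes the support of $m$.

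\begin{theorem}\label{residue}
For $p\geq2$ one has
$$\ch_p(V)=(-1)^{p-1}\big(M_{p-1,1}+(p-1)M_{p,0}\big)\qquad\text{in }H^{2p}_{\cD}(X,\Q(p)).$$
In particular, if the $\Q$--span of the eigenvalues of the residues does not
contain $1$, then $c_p^{\cD}(V)$ is torsion for all $p\geq2$.
\end{theorem}

The right side involves only the ranks and determinants of the eigenbundles along
the boundary. The last assertion covers nilpotent residues. It also applies to a
logarithmic extension of any local system whose local eigenvalues generate a
torsion--free subgroup of $\C^\times$: choose their logarithms by a homomorphism.

\subsection{Earlier work}
Reznikov \cite{Re} proved that the classes are torsion for $X=U$ projective. Iyer
and Simpson treated a smooth divisor in \cite{IS1} and two transversal components
in \cite{IS2}. Their paper \cite{IS3} is the closest to this one. It proves
torsion for $X$ projective and $D$ with simple normal crossings, and treats
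quasi--unipotent monodromy by means of parabolic bundles. It also extends the
theorem of Deligne and Sullivan \cite{DS} to canonical extensions and gives some
torsion bounds.

Theorem \ref{main} replaces torsion by the optimal bound, and does so for open and
for non--algebraic $X$. For the topological Chern classes of representations, the
Galois argument is due to Grothendieck \cite{Gr}. The sharp bounds for finite
groups are due to Eckmann and Mislin \cite{EM}, and our examples in (d) are of
their kind. Part (c) is an analogue of \cite{DS} for secondary classes. Maillot and
R\"ossler \cite{MR} conjecture uniform bounds for the orders of the Chern classes of
Gauss--Manin bundles of semistable fibrations. Corollary \ref{cor}(ii) gives such a
bound in Deligne cohomology over a projective base.

Theorem \ref{residue} refines the residue formula in de Rham cohomology of Ohtsuki
\cite{Oh} and Esnault--Viehweg \cite[Appendix B]{EV}. It extends the parabolic
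Reznikov theorems of \cite{IS0,IS3} from rational to complex residues. We prove it
only for projective $X$, and we do not define classes with coefficients in $\C/\Z$
in that generality.

\subsection{The method}
Three points differ from the treatment in \cite{IS2,IS3}.

\textbf{(A) No filtrations are chosen.} We map $X$ to the nerve of a category whose
objects are all unipotent subgroups of $GL_r(R)$. By a theorem of Clausen and
{\O}rsnes Jansen, this nerve has the integral homology of $GL_r(R)$. The map is
functorial in the ring $R$. This gives rigidity, and it allows both Galois
conjugation and reduction modulo a prime.

\textbf{(B) No deformation to a variation of Hodge structure is used for Theorem
\ref{main}.} We return to Reznikov's remark that the volume form of a pluriharmonic
metric vanishes pointwise, and show that the boundary contributes nothing.

\textbf{(C) Irrational residues are treated as having weight zero.} If the residue
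eigenvalues lie in $\ker\tau$, the connection is semistable with vanishing rational
Chern classes. It then has the same class in $K$--theory as a nilpotent Higgs
bundle, and this leads back to the unipotent case.

\subsection{Outline}
\S\ref{patched} defines the classes. \S\ref{classifying} constructs the classifying
map. \S\ref{harmonic} provides the pluriharmonic metrics, and \S\ref{volume} deduces
the vanishing of the volume regulators. Theorem \ref{main} is proved in
\S\ref{proofmain} and Theorem \ref{residue} in \S\ref{residues}.

We use the standard properties of differential characters \cite{CS}. Since $\C/\Z$
is divisible, a class in $H^k(-,\C/\Z)$ is the same thing as a homomorphism
$H_k(-,\Z)\to\C/\Z$. Linear groups are discrete when we take their homology.

\section{The patched connection}\label{patched}

A \emph{standard chart} is a polydisc $P$, relatively compact in a larger coordinate
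polydisc, in which the divisor is $z_1\cdots z_k=0$. The local monodromies $T_i$ are
commuting flat automorphisms of $E|_{P-D}$. Put $N_i=\log T_i$. If $v$ is a
multivalued flat frame, then
$$\exp\Big(-\sum_i N_i\frac{\log z_i}{2\pi\ii}\Big)v$$
is a frame of $\ov E|_P$, the \emph{Deligne frame}. The $N_i$ are constant in it, and
it is flat for the connection
$$d_P=\nabla+\sum_iN_i\,\frac{dz_i}{2\pi\ii z_i}.$$

\begin{definition}
A smooth connection $\nabla'$ on $\ov E$ is \emph{patched} if, near every point of
$X$, there is a filtration of $\ov E$ by $\nabla$--stable holomorphic subbundles
which is strictly lowered by $\nabla'-\nabla$ off $D$.
\end{definition}

The connections used in \cite{IS1,IS2,IS3} are of this kind. The curvature of a
patched connection is strictly triangular. Its Chern forms therefore vanish, and its
Cheeger--Simons characters lie in $H^{2p-1}(X,\C/\Z)$.

\begin{lemma}\label{indep}
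Patched connections exist, and all of them define the same classes $\hc_p(\rho/X)$.
\end{lemma}
\begin{proof}
Take a locally finite cover by standard charts $P_\alpha$, so fine that the charts
containing any given point $x$ all lie in one standard chart $P$. With a partition of
unity put $\nabla^\#=\sum\zeta_\alpha d_{P_\alpha}$. Near $x$,
\begin{equation}\label{local}
\nabla^\#=d_P+\sum_iN_i\,\alpha_i
\end{equation}
for smooth scalar $(1,0)$--forms $\alpha_i$. A flag which triangularizes the $N_i$
shows that $\nabla^\#$ is patched.

Let $\nabla'$ be patched. If the cover is fine enough, each $P$ carries one of the
filtrations for $\nabla'$. On its graded pieces $\nabla$ has no poles, so the $N_i$
strictly lower it. The segment from $\nabla'$ to $\nabla^\#$ is then a connection on
$X\times[0,1]$ with strictly triangular curvature, so its ends have the same
classes. One cover can be used for any two given patched connections.
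\end{proof}

Pullbacks and direct sums of patched connections are patched. Hence the classes are
functorial for holomorphic maps $f:X'\to X$ with $f^{-1}(D)\subset D'$, and satisfy
the Whitney formula. The Bockstein of $\hc_p(\rho/X)$ is $c_p(\ov E)$, up to sign.
Since $\nabla^\#$ is compatible with the holomorphic structure, $\hc_p(\rho/X)$ lifts
$c_p^{\cD}(\ov E)$ when $X$ is projective \cite{DHZ}.

\section{The classifying map}\label{classifying}

\subsection{The category of unipotent subgroups}
In this section $R$ is an infinite field, a valuation ring with infinite residue
field, or the coordinate ring of a smooth connected affine complex curve.

Let $\cN_r(R)$ be the following category. Its objects are the subgroups
$G\subset GL_r(R)$ consisting of unipotent matrices. A morphism $G\to G'$ is a coset
$G'g$ with $gGg^{-1}\subset G'$, and composition is multiplication. The category is
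functorial in $R$. The automorphism group of the trivial subgroup is $GL_r(R)$.

\begin{proposition}\label{homiso}
The map $BGL_r(R)\to|\cN_r(R)|$ is an isomorphism on integral homology.
\end{proposition}
\begin{proof}
Let $\mathrm{RBS}(R^r)$ be the category of \cite{CO}. Its objects are the flags $\cF$
of direct summands of $R^r$. A morphism $\cF\to\cF'$ is a coset $gU_\cF$ such that
$g\cF$ refines $\cF'$, where $U_\cF$ is the group of automorphisms preserving $\cF$
and acting trivially on $\Gr\cF$. By \cite[Theorem 1.3]{CO}, the map
$BGL_r(R)\to|\mathrm{RBS}(R^r)|$ is an integral homology isomorphism whenever $R$ is
a domain which is an algebra over a local ring with infinite residue field.

The rule $\cF\mapsto U_\cF$, $gU_\cF\mapsto U_\cF g^{-1}$ is a functor
$j:\mathrm{RBS}(R^r)^{op}\to\cN_r(R)$. By Quillen's Theorem A \cite{Qu}, it suffices
to show that each comma category $G\backslash j$ is contractible. The map
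$(\cF,U_\cF g)\mapsto g^{-1}\cF$ is an equivalence from $G\backslash j$ to the poset
of flags with $G\subset U_\cF$. For our rings, flags of summands of $R^r$ are the same
as flags of subspaces of $V=K^r$, where $K$ is the fraction field.

This poset is contractible, by induction on $\dim V$ (compare \cite{IS3}). Send a flag
$0\subsetneq V_1\subsetneq\cdots$ to $V_1$. The target is the poset of nonzero
subspaces of $V^G$. It is nonempty by Kolchin's theorem and has a largest element. For
$W$ in it, inserting $W$ retracts the poset of flags with $V_1\supset W$ onto the poset
of flags with $V_1=W$. The latter is the poset attached to $V/W$. Theorem A applies
again.
\end{proof}

\subsection{The map attached to $\rho$}
Let $\rho:\pi_1(U)\to GL_r(R)$ be unipotent along $D$. Triangulate $X$ so that $D$ is
a subcomplex and every open star lies in a standard chart. Let $\cA$ be the set of
simplices, with $a\leq b$ when $b$ is a face of $a$. Then $|\cA|=X$, and $a\leq b$
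implies $\St(a)\subset\St(b)$.

The set $\St(a)-D$ is connected. Choose a point in it and a basis of the fibre of the
local system there. Its monodromy group $G_a\subset GL_r(R)$ is unipotent. For
$a\leq b$, transport along paths in $\St(b)-D$ defines a coset $G_bg_{ba}$. This is a
functor $\phi_\rho:\cA\to\cN_r(R)$. By Proposition \ref{homiso} it induces
$$\rho_*:H_*(X,\Z)\longrightarrow H_*(GL_r(R),\Z).$$
Other choices of points and bases give an isomorphic functor. The map $\rho_*$ commutes
with homomorphisms $R\to R'$ and with stabilization. Rationally it is a map of
coalgebras. It is zero in positive degrees if $\rho$ is trivial.

\subsection{Comparison with the patched connection}
Write $\hc_p\in H^{2p-1}(GL_r(\C),\C/\Z)$ for the universal class of flat bundles.

\begin{proposition}\label{compare}
For $R=\C$ and $z\in H_{2p-1}(X,\Z)$ we have $\hc_p(\rho/X)(z)=\hc_p(\rho_*z)$.
\end{proposition}
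\begin{proof}
\emph{Realizations.} Let $\cA$ be any poset and $\phi:\cA\to\cN_r(\C)$ any functor,
given by groups $G_a$ and cosets $G_bg_{ba}$. The Zariski closure $\ov G_a$ is a
contractible Lie group. An \emph{$\cA$--cover} of a manifold $M$ is an open cover
$(V_a)_{a\in\cA}$, with finitely many nonempty members, such that
$V_a\cap V_b=\emptyset$ unless $a$ and $b$ are comparable. A \emph{realization} of
$\phi$ is a smooth bundle on $M$ with trivializations $t_a$ over $V_a$ such that
$t_bt_a^{-1}$ takes values in $\ov G_bg_{ba}$ for $a\leq b$.

Realizations exist. Add the sets $V_b$ one at a time, in an order extending that of
$\cA$. Over $V_b\cap\bigcup_{a<b}V_a$, the maps $g_{ba}t_a$ reduce the structure group
of the bundle already built to $\ov G_b$. This reduction has a section, which we use to
glue in the trivial bundle on $V_b$. The same argument, with sections prescribed at the
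ends, joins any two realizations by one on $M\times[0,1]$.

Let $d_a$ be the trivial connection for $t_a$, and $(\zeta_a)$ a partition of unity.
Given $x\in M$, let $b$ be the largest index with $x\in\mathrm{supp}\,\zeta_b$. Near
$x$, in the trivialization $t_b$, the connection $\sum\zeta_ad_a$ has values in
$\mathrm{Lie}\,\ov G_b$. So its Chern forms vanish, and it defines a class
$c(\phi,M)\in H^{2p-1}(M,\C/\Z)$. This class is independent of the realization and of
the partition of unity. It commutes with pullback and is unchanged by shrinking the
$V_a$.

\emph{The universal class.} For finite $\cA$, take for $M$ a neighbourhood of $|\cA|$
in $\R^\cA$ which deformation retracts onto $|\cA|$, covered by the preimages of the
open stars of the vertices. We obtain $c(\phi)\in H^{2p-1}(|\cA|,\C/\Z)$. For any
$\cA$--cover we then have $c(\phi,M)=\zeta^*c(\phi)$, where $\zeta:M\to|\cA|$ is given
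by the partition of unity.

Let $f:\cA'\to\cA$ be order preserving. An $\cA'$--cover gives an $\cA$--cover by
taking unions over the fibres of $f$, and a realization of $\phi$ then gives one of
$\phi f$. Hence $c(\phi f)=|f|^*c(\phi)$. Passing to the limit over finite subposets
defines $c(\phi)$ for all $\cA$, with the same properties.

Every small category receives a functorial weak equivalence from a poset, its second
subdivision \cite{dH}. Applying this to $\cN_r(\C)$ gives a class $c$ on $|\cN_r(\C)|$
with $c(\phi)=|\phi|^*c$ for every $\phi$. If all $G_a$ are trivial, a realization is
just the associated flat bundle. So $c$ restricts to $\hc_p$ on $BGL_r(\C)$.

\emph{The canonical extension.} Now take $\phi=\phi_\rho$, and let $M\subset X$ be a
relatively compact open set carrying $z$. Let $V_a\subset\St(a)$ be the open star of
the barycentre of $a$ in the barycentric subdivision. These sets give an $\cA$--cover
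of $M$, and $\zeta$ is homotopic to the inclusion.

In a standard chart containing $\St(a)$, form the Deligne frame using only those
branches of $D$ which meet $\St(a)$. Since $\St(a)$ is contractible, this is a frame
$t_a$ of $\ov E|_{\St(a)}$. Off $D$ it differs from the chosen flat frame by a function
with values in $\ov G_a$. Thus the $t_a$ make $\ov E$ a realization of $\phi_\rho$. The
connection $\sum\zeta_ad_a$ is patched, so $\hc_p(\rho/X)(z)=c(|\phi_\rho|_*z)=\hc_p(\rho_*z)$.
\end{proof}

Let $\cR$ be the variety of rank $r$ representations of $\pi_1(U)$ which are unipotent
along $D$. It is defined over $\Q$.

\begin{corollary}[Rigidity]\label{rigid}
For $p\geq2$, the class $\hc_p(\rho/X)$ is constant on each connected component of
$\cR(\C)$. In particular it depends only on the character of $\rho$.
\end{corollary}
\begin{proof}
It suffices to treat a family $\rho$ over $R=\cO(C)$, where $C$ is a smooth connected
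affine curve. By Proposition \ref{compare}, the value of $\hc_p(\rho_t/X)$ on $z$ is
$\hc_p$ of the specialization at $t\in C$ of $\rho_*z\in H_{2p-1}(GL_r(R),\Z)$. This is
independent of $t$, by rigidity for flat bundles \cite[Proposition 2.9]{CS}. Finally, a
representation lies in the same component as its semisimplification.
\end{proof}

\section{Pluriharmonic metrics}\label{harmonic}

In this section $(\ov X,\omega_0)$ is K\"ahler of dimension $n\geq2$, and
$\Delta=\ov X-U=\sum\Delta_i$ is a divisor with simple normal crossings. The flat bundle
$(E,\nabla)$ on $U$ is arbitrary. Given a hermitian metric $h$, write
$\nabla=\nabla_h+\psi$ with $\nabla_h=\partial+\db$ unitary and $\psi=\theta+\theta^*$
self--adjoint, where $\theta$ has type $(1,0)$. Norms of forms refer to a metric of
Poincar\'e type on $U$.

\begin{proposition}\label{pluri}
If $(E,\nabla)$ is semisimple, there is a metric $h$ with $\db\theta=0$ and
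$\theta\wedge\theta=0$, such that $|\psi|$ is bounded near every point of $\ov X$ at
which the local monodromies are unipotent.
\end{proposition}

For $\Delta=\emptyset$ this is Corlette's theorem \cite{Co1}. The existence of such
metrics on open manifolds goes back to Jost and Zuo \cite{JZ}, and detailed proofs for
quasi--projective varieties are in \cite{Mo3,DM}. We include a proof because we need the
K\"ahler case. Like those proofs, it renormalizes the energy and then applies a Bochner
formula. We may assume that $\Delta\neq\emptyset$ and that $E$ is irreducible.

\subsection{The metric on $U$}
The monodromy $T_i$ around $\Delta_i$ is a flat automorphism of $E$ on $\cT_i\cap U$, for
some neighbourhood $\cT_i$ of $\Delta_i$. After shrinking, the $T_i$ commute on overlaps.
Let $u_i=-\log\|s_i\|$, where $s_i$ is the canonical section of $\cO(\Delta_i)$. Choose the
norm so that $u_i\geq2$ and $u_i$ is constant outside a compact subset of $\cT_i$. Put
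$u=\sum u_i$. For $K$ large,
$$\omega=K\omega_0-\sum\ii\partial\db\log u_i=\omega'+\sum u_i^{-2}\,\ii\partial u_i\wedge\db u_i$$
is a K\"ahler metric of Poincar\'e type, with $\omega'$ comparable to $\omega_0$. Every
power of $\log u$ is integrable.

Let $J$ act by $-\ii$ on $(1,0)$--forms and by $\ii$ on $(0,1)$--forms, so that $d^cf=Jdf$.
Put $\eta_i=-d^cu_i$. Locally near $\Delta_i$ it is $d\arg z_i$ plus a smooth form. The
form $\Theta_i=d\eta_i$ is smooth on $\ov X$ and supported in $\cT_i$. We have
\begin{equation}\label{eta}
|\eta_i|\leq Cu_i,\qquad d^*\eta_i=0,\qquad |\langle\eta_i,\eta_j\rangle|\leq C\quad(i\neq j).
\end{equation}
The first statement is clear and the second is a K\"ahler identity. For the third, work
near $\Delta_i$ and let $\xi=z_i\,\partial/\partial z_i$. Its $\omega'$--length is
$O(|z_i|)$, and $\partial u_j(\xi)=-\frac12\delta_{ij}+O(|z_i|)$. So $\db u_i$ is
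$\omega$--dual to a constant multiple of $u_i^2\xi$, up to an error $O(|z_i|u_i^2)$. Hence
$\langle\eta_i,\eta_j\rangle=O(|z_i|u_i^2u_j)$. This is bounded where $u_i\geq u_j$, and we
conclude by symmetry.

Fix a smooth decreasing function $\varphi$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. The cutoff functions $\varphi_k=\varphi(\log u-k)$ have compact support in $U$
and increase to $1$. The forms $d\varphi_k$ and $dd^c\varphi_k$ are uniformly bounded and
tend to $0$ pointwise.

\subsection{Renormalized energy}
Let $S_i$ be the flat endomorphism acting by $-\frac1{2\pi}\log|\lambda|$ on the generalized
$\lambda$--eigenspace of $T_i$. Let $W^i_c$ be the sum of the eigenspaces of $S_i$ with
eigenvalue at most $c$. Let $S_i^h$ be the self--adjoint endomorphism which equals $c$ on the
orthogonal complement of $W^i_{<c}$ in $W^i_c$. Then $|S_i^h|^2=\tr S_i^2$ is constant, and
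$B_i:=S_i-S_i^h$ strictly lowers $W^i$.

In flat frames of the graded pieces, with their induced metrics,
$$\beta_i^h:=\tr(S_i^h\psi)=-\tfrac12\sum_c c\;d\log\det\big(h|_{\Gr_cW^i}\big).$$
So $\beta_i^h$ is a closed form on $\cT_i\cap U$. Its period around $\Delta_j$ is
$2\pi c_{ij}$, where $c_{ij}:=\tr(S_iS_j)$ is locally constant on $\cT_i\cap\cT_j$. Moreover
$\beta_i^h-\beta_i^{h'}=db$ for a function $b$ which vanishes wherever $h=h'$. Put
$$\psi^{\ren}=\psi-\sum_iS_i^h\eta_i .$$
Then
\begin{equation}\label{energy}
|\psi^{\ren}|^2=|\psi|^2-2\sum_i\langle\beta_i^h,\eta_i\rangle+\sum_ic_{ii}|\eta_i|^2
+\sum_{i\neq j}\tr(S_i^hS_j^h)\langle\eta_i,\eta_j\rangle .
\end{equation}
By \eqref{eta}, the last sum is bounded independently of $h$.

\begin{lemma}\label{model}
There is a metric $h_0$ with $\psi^{\ren}_{h_0}\in L^2$.
\end{lemma}
\begin{proof}
In a small standard chart, choose a flat frame $v_1,\dots,v_r$ adapted to the joint
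generalized eigenspaces, in which the $T_i$ are upper triangular. Write $T_i=\exp(2\pi L_i)$
with commuting upper triangular $L_i$. The frame $e_a=\exp(-\sum L_i\arg z_i)v_a$ is
single--valued. Declare it orthogonal, with $|e_a|=u^a$. Then the $S_i$ are self--adjoint, and
the strictly triangular parts of the $L_i$ have norm $O(1/u)$. Since $d\log u$ is bounded, so
is $\psi-\sum S_i\,d\arg z_i$.

Cover $\ov X$ by finitely many coordinate balls $\{|z|<1\}$ lying in such charts, with local
metrics $h_\alpha$. Put $\zeta_\alpha=\exp(-1/(1-|z|^2))$ and $h_0=\sum\zeta_\alpha h_\alpha$.
Work near a point $x$, with only those $\alpha$ whose closed ball contains $x$. On sectors, the
frames $e$ differ from flat frames by bounded matrices with bounded inverses. Hence
$h_\alpha\leq Cu^{2r}h_0$. Also $\zeta_\alpha h_\alpha\leq h_0$ and
$|d\zeta_\alpha|\leq C\zeta_\alpha(\log\zeta_\alpha)^2$. Together these give
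$$|d\zeta_\alpha|\,h_\alpha\leq C(\log\zeta_\alpha)^2\min(1,\zeta_\alpha u^{2r})\,h_0\leq C'(\log u)^2h_0 .$$
The $S_i$ with $x\in\Delta_i$ are self--adjoint for every $h_\alpha$, hence for $h_0$. Since
$\nabla h=-2h(\psi\,\cdot,\cdot)$ is linear in $h$, we obtain
$|\psi^{\ren}_{h_0}|\leq C(\log u)^2$ near $x$.
\end{proof}

\begin{lemma}\label{harm}
There is a harmonic metric $h$ with $\psi^{\ren}\in L^2$.
\end{lemma}
\begin{proof}
Exhaust $U$ by compact connected domains $U_k$ with smooth boundary. Let $h_k$ be the harmonic
metric which minimizes $\int_{U_k}|\psi|^2$ among metrics equal to $h_0$ on $\partial U_k$
\cite{Ha,Co2}. Since $d^*\eta_i=0$, we have
$\int_{U_k}\langle\beta_i^{h_k}-\beta_i^{h_0},\eta_i\rangle=0$. So \eqref{energy} gives
$$\int_{U_k}|\psi^{\ren}_{h_k}|^2\leq\int_U|\psi^{\ren}_{h_0}|^2+C .$$
The energy of $h_k$ is thus bounded on compact sets. By the Eells--Sampson inequality and the
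mean value inequality, so is $|\psi_{h_k}|$.

Consequently each monodromy operator has bounded $h_k$--norm at the base point. These operators
span the matrix algebra, by irreducibility. So after multiplying the $h_k$ by constants, they
stay in a compact set of metrics at the base point. By elliptic regularity a subsequence
converges smoothly on compact sets. Fatou's lemma finishes the proof.
\end{proof}

\subsection{Pluriharmonicity}
Fix $h$ as in Lemma \ref{harm}.

\begin{lemma}\label{angle}
The function $u_iu_j\,|\tr(S_i^hS_j^h)-c_{ij}|$ is integrable on
$\mathrm{supp}\,\eta_i\cap\mathrm{supp}\,\eta_j$.
\end{lemma}
\begin{proof}
Put $y_i=|B_i|(1+|B_i|^2)^{-1/2}$. As $S_j$ preserves $W^i$, we have $\tr(B_iS_j)=0$. Therefore
$$\tr(S_i^hS_j^h)-c_{ij}=\tr(B_iB_j)=-\tr(B_iS_j^h)=-\tr(S_i^hB_j).$$
This is bounded by a constant times each of $1$, $|B_i|$, $|B_j|$ and $|B_i||B_j|$, hence by
$Cy_iy_j$. So it suffices to show that $u_iy_i$ is square integrable near $\Delta_i$.

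On a circle $z_i=|z_i|e^{\ii t}$, with the other coordinates fixed, write
$\psi(\partial_t)=S_i^h+\varepsilon$. Then $|\varepsilon|\leq C(|\psi^{\ren}|/u_i+|z_i|)$. Since
$S_i$ is flat and $|S_i|^2=c_{ii}+|B_i|^2$,
$$\partial_t|B_i|^2=-2\langle[S_i^h,B_i],B_i\rangle-2\,\mathrm{Re}\tr\big(\varepsilon[S_i,S_i^*]\big)
\geq2\delta|B_i|^2-C|\varepsilon|\big(|B_i|+|B_i|^2\big).$$
Here $\delta>0$ is a lower bound for the gaps between eigenvalues of $S_i$. Divide by $1+|B_i|^2$
and integrate around the circle. The left side integrates to zero, so
$\int y_i^2\,dt\leq C\int|\varepsilon|y_i\,dt$. Hence $\int y_i^2\,dt\leq C\int|\varepsilon|^2dt$.
Now multiply by $\log^2|z_i|$ and integrate over the remaining variables.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pluri}]
\emph{The Bochner formula.} Flatness of $\nabla$ gives
$$\partial\db\tr(\theta\wedge\theta^*)=\tr\big(\db\theta\wedge(\db\theta)^*\big)-2\tr\big(\theta^2\wedge(\theta^2)^*\big).$$
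As $h$ is harmonic, $\db\theta$ is primitive. This yields the Siu--Sampson formula, in the form
used in \cite{Mo3}:
$$dd^c\tr(\psi\wedge J\psi)\wedge\omega^{n-2}=Q\,\omega^n,\qquad Q=c\,\big(|\db\theta|^2+2|\theta^2|^2\big),\quad c>0 .$$
Note that $J\eta_i=du_i$, and that $\eta_i\wedge J\beta^h_i$ has the same $(1,1)$--part as
$\beta^h_i\wedge du_i$. Expanding $\psi^{\ren}$ and using Lemma \ref{angle}, we see that
$\tr(\psi\wedge J\psi)$ is the $(1,1)$--part of
$$\alpha+2\sum_i\beta_i^h\wedge du_i-\sum_{i,j}c_{ij}\,\eta_i\wedge du_j,\qquad\text{with }\alpha\in L^1 .$$
Multiply by $dd^c\varphi_k\wedge\omega^{n-2}$ and integrate. The first term tends to $0$ by
dominated convergence. The second is closed, so it contributes $0$. Since
$dd^c(\eta_i\wedge du_j)=-\Theta_i\wedge\Theta_j$, we get
$$\int\varphi_kQ\,\omega^n=o(1)+\sum_i\int\varphi_k\,\Theta_i\wedge\kappa_i\wedge\omega^{n-2},
\qquad\kappa_i:=\sum_jc_{ij}\Theta_j .$$
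The form $\kappa_i$ is smooth and closed on $\cT_i$. By the Poincar\'e--Lelong formula it
represents a multiple of the class of the real divisor $\sum_jc_{ij}\Delta_j$ in $H^2(\cT_i,\R)$.
This class is zero, since the divisor is the residue of the closed form $\beta_i^h/2\pi$. So
$\Theta_i\wedge\kappa_i$ is the differential of a smooth form on $\ov X$, and the last integrals
tend to $0$ by Stokes' theorem. Hence $Q=0$.

\emph{The bound.} This is a case of Simpson's main estimate \cite{Si1}. Take a standard chart with
branches $z_1,\dots,z_k$, all with unipotent monodromy. The corresponding $S_i$ vanish, so $\psi$ is
in $L^2$ on the chart. Write $\theta=\sum\theta_jdz_j$, and let $a_m$ be the coefficient of degree
$m$ of the characteristic polynomial of $\theta_j$. It is holomorphic off $\Delta$, and
$$|a_m|^{2/m}\prod_{i\leq k,\ i\neq j}|z_i|^{-2}u_i^{-2}$$
is integrable for Lebesgue measure. By the sub--mean value inequality, $a_m$ is meromorphic. It has
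no pole along $z_i=0$ for $i\neq j$, and a pole of order less than $m$ along $z_j=0$ if $j\leq k$.
The eigenvalues $\mu$ of $\theta_j$ are therefore bounded if $j>k$, and are $O(|z_j|^{-1+1/r})$ if
$j\leq k$.

Restrict to a disc or punctured disc in the $z_j$--direction, with Poincar\'e metric
$\lambda|dz_j|^2$. Then $\sum|\mu|^2\leq C\lambda$, uniformly in the other coordinates. We have the
standard inequalities
$$\partial_{z_j}\partial_{\bar z_j}\log|\theta_j|^2\geq\frac{|[\theta_j,\theta_j^*]|^2}{|\theta_j|^2},
\qquad|[\theta_j,\theta_j^*]|\geq c'\Big(|\theta_j|^2-\sum|\mu|^2\Big).$$
So wherever $|\theta_j|^2\geq2C\lambda$, the metric $|\theta_j|^2|dz_j|^2$ has curvature below a
fixed negative constant. The Ahlfors--Schwarz lemma gives $|\theta_j|^2\leq C'\lambda$.
\end{proof}

\section{Vanishing of the volume regulators}\label{volume}

We return to the setting of Theorem \ref{main}.

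\begin{proposition}\label{vol}
For $p\geq2$ we have $\Imm\hc_p(\rho/X)=0$ in $H^{2p-1}(X,\R)$.
\end{proposition}
\begin{proof}
\emph{Reductions.} Choose a modification of $\ov X$ which is K\"ahler and on which the preimage of
$\ov X-U$ is a simple normal crossings divisor. Over $X$ it is proper of degree one, so pullback is
injective on real cohomology. We may thus assume that we are in the setting of \S\ref{harmonic}; in
dimension at most one there is nothing to prove. By Corollary \ref{rigid} we may assume that $\rho$
is semisimple. Let $h$ be given by Proposition \ref{pluri}. Then $|\psi|$ is bounded on every
standard chart of $(X,D)$.

\emph{The volume form.} Let $\nabla'=\nabla'_g+\psi'$ be any connection, with curvature $\Omega$,
decomposed with respect to a metric $g$. Let $v(\nabla',g)$ be the transgression form of $c_p$ along
$\nabla'_g+s\psi'$, $-1\leq s\leq1$. The curvature along this segment is
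$$\tfrac{1+s}2\,\Omega-\tfrac{1-s}2\,\Omega^*-(1-s^2)\,\psi'^2 ,$$
so $v(\nabla',g)$ is a universal polynomial in $\psi'$, $\Omega$ and $\Omega^*$. The two ends have
complex conjugate differential characters. Hence, if the Chern forms of $\nabla'$ vanish,
$v(\nabla',g)$ is closed and represents $2\ii\Imm\hc_p(\nabla')$.

For a flat connection, $v$ is a nonzero constant times $\tr\psi'^{\,2p-1}$, which is the Borel form.
For our metric,
$$\psi^{2p-1}=\theta(\theta^*\theta)^{p-1}+\theta^*(\theta\theta^*)^{p-1}.$$
By cyclicity and $\theta^2=0$, its trace is zero for $p\geq2$ \cite{Re}. So $v(\nabla,h)=0$ on $U$.

Let $g_0$ be a smooth metric on $\ov E$, and let $\nabla^\#$ be as in \eqref{local}. We claim that
\begin{equation}\label{primitive}
v(\nabla^\#,g_0)=d\gamma\ \text{ on }U,\qquad\text{with }|\gamma|\leq C\log u\ \text{ locally on }X.
\end{equation}
Grant this, and let $\alpha$ be a closed form of complementary degree with compact support in $X$.
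Then
$$\int_Xv(\nabla^\#,g_0)\wedge\alpha=-\lim_k\int d\varphi_k\wedge\gamma\wedge\alpha=0,$$
because $\log u$ is integrable. The proposition follows by Poincar\'e duality.

\emph{The size of $N_i$.} In a standard chart, the circles around $z_i=0$ have length $O(1/u_i)$. So
the singular values $e^{s_j}$ of $T_i$ satisfy $s_j=O(1/u_i)$, and $\sum s_j=0$. Triangularizing $T_i$
in an orthonormal basis gives
$$|T_i-1|_h^2=|T_i|_h^2-r=\sum_j(e^{2s_j}-1-2s_j)=O(u_i^{-2}).$$
Hence $|N_i|_h=O(1/u_i)$, and $N_i\,dz_i/z_i$ is bounded.

\emph{Changing the connection.} By \eqref{local}, we have locally $\nabla^\#-\nabla=\sum N_i\alpha_i'$,
where $\alpha_i'=\alpha_i+dz_i/2\pi\ii z_i$. This is bounded for $h$. On $U\times[0,1]$ the connection
$\nabla+t(\nabla^\#-\nabla)$ has curvature $\sum N_i\,d(t\alpha_i')$, which is nilpotent and bounded.
Its form $v$ for the metric $h$ is therefore closed and bounded. Integration over $[0,1]$ shows that
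$v(\nabla^\#,h)$ is the differential of a form which is bounded locally on $X$.

\emph{Changing the metric.} Join $g_0$ to $g_1=h$ by the pointwise geodesic $g_t$ in the space of
metrics. In the Deligne frame, $g_0$ and $h$ are maps to $GL_r(\C)/U(r)$. Both are Lipschitz for the
Poincar\'e metric; for $h$ this holds because $\psi$ and $d_P-\nabla$ are bounded. The target has
nonpositive curvature, so the $g_t$ are uniformly Lipschitz. Points of the chart are at distance
$O(\log u)$ from a fixed point, so $|\partial_tg_t|=\mathrm{dist}(g_0,h)=O(\log u)$. Finally,
$|N_i|^2_{g_t}$ is a convex function of $t$, hence bounded.

Now consider the pullback of $\nabla^\#$ to $U\times[0,1]$ with the metric $(g_t)$. Its curvature
$\sum N_i\,d\alpha_i$ is bounded. Its form $\psi'$ is bounded except for the $dt$--component, which is
$O(\log u)$. So its form $v$ is closed and $O(\log u)$. Integrating over $[0,1]$ and adding the
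previous step gives \eqref{primitive}.
\end{proof}

\section{Proof of the main theorem}\label{proofmain}

Let $\cO$ denote a valuation ring of $\Qb$ of residue characteristic $\ell>0$. It is strictly
henselian, with residue field $\ov{\mathbb F}_\ell$.

\subsection{Torsion in the homology of the linear group}

\begin{lemma}\label{torsion}
Let $\rho:\pi_1(U)\to SL_r(\cO)$ be unipotent along $D$. For $z\in H_k(X,\Z)$ with $k>0$, the class
$\rho_*z$ is torsion in $H_k(GL_N(\cO),\Z)$ for $N$ large.
\end{lemma}
\begin{proof}
Suppose that $\rho_*:H_k(X,\Q)\to H_k(GL(\cO),\Q)$ is nonzero, with $k>0$ minimal. As $\rho_*$ is a map
of coalgebras, its image in degree $k$ consists of primitive elements. By the Milnor--Moore theorem
these form $K_k(\cO)_\Q$. The group $K_1(\cO)$ is detected by the determinant, so $k\geq2$.

By the localization sequence \cite{Qu} and the finiteness of the higher $K$--groups of finite fields,
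$K_k(\cO)_\Q$ injects into $K_k(\Qb)_\Q$. By Borel's theorem \cite{Bo}, this group is zero for even
$k$. For $k=2p-1\geq3$ it is detected by the Borel classes $\Imm\hc_p\circ\sigma_*$, with
$\sigma\in\Gal(\Qb/\Q)$. But by Propositions \ref{compare} and \ref{vol},
$$\Imm\hc_p(\sigma_*\rho_*z)=\Imm\hc_p({}^\sigma\!\rho/X)(z)=0 .$$
This is a contradiction.
\end{proof}

\begin{lemma}\label{galois}
Let $x\in H_{2p-1}(GL_N(\cO),\Z)$ be torsion.
\begin{itemize}
\item[(i)] For $\sigma\in\Aut(\C)$ we have $\hc_p(\sigma_*x)=\chi(\sigma)^p\,\hc_p(x)$.
\item[(ii)] If $x$ maps to zero in $H_{2p-1}(GL_N(\ov{\mathbb F}_\ell),\Z)$, then the order of
$\hc_p(x)$ is a power of $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
For a strictly henselian local ring $R$ in which $m$ is invertible, Grothendieck \cite{Gr} defines
Chern classes
$$c_p\in H^{2p}\big(GL_N(R),\mu_m(R)^{\otimes p}\big).$$
They are natural in $R$ and compatible as $m$ varies. For $R=\C$, with $\mu_m$ trivialized by
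$e^{2\pi\ii/m}$, they are the topological Chern classes modulo $m$.

If $mx=0$, then $x$ is the Bockstein of some $y\in H_{2p}(GL_N(\cO),\Z/m)$. The Bockstein of $\hc_p$
is $\pm c_p$, so
$$\hc_p(x)=\pm\tfrac1m\langle c_p,y\rangle\in\tfrac1m\Z/\Z,$$
with a universal sign. Naturality with respect to $\sigma:\C\to\C$ gives (i).

For (ii), multiply $x$ by a power of $\ell$ so that $m$ can be taken prime to $\ell$. By naturality,
$\langle c_p,y\rangle$ can be computed on the image $\bar y$ of $y$ over $\ov{\mathbb F}_\ell$. The
Bockstein of $\bar y$ is zero, so $\bar y$ lifts to an integral class $y'$. This class is torsion,
since $GL_N(\ov{\mathbb F}_\ell)$ is locally finite. Let $m'$ be the prime--to--$\ell$ part of its
order. The value of $c_p$ modulo $mm'$ on $y'$ is killed by $m'$. Hence it is zero modulo $m$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Determinants.} The character $\det\rho$ extends to $X$. Put $\rho'=\rho\oplus(\det\rho)^{-1}$ and
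$e=\hc_1(\rho/X)$. By the Whitney formula,
\begin{equation}\label{det}
\hc_p(\rho/X)=\hc_p(\rho'/X)+\sum_{j=1}^{p-2}\hc_{p-j}(\rho'/X)\,e^j+e^p .
\end{equation}
The product of two flat differential characters is, up to sign, the cup product of either one with
the Bockstein of the other. So it depends only on the two Bocksteins, and it does so bilinearly. The
Bockstein of $e$ is given by the restriction of $\det\rho$ to the finite group $H_1(X,\Z)_{\rm tors}$.
It is therefore torsion, and it is multiplied by $\chi(\sigma)$ when $\rho$ is replaced by
${}^\sigma\!\rho$. Under the hypothesis of (c) it has $\ell$--power order. By \eqref{det}, it suffices
to prove (a) and (c) when $\det\rho=1$.

\emph{Part {\rm(a)}.} Every connected component of the subvariety $\{\det\rho=1\}$ of $\cR$ contains a
$\Qb$--point, and $\Aut(\C)$ permutes these components. By Corollary \ref{rigid} we may assume that
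$\rho$ is defined over $\Qb$. It is then defined over some $\cO$. Now apply Proposition
\ref{compare}, Lemma \ref{torsion} and Lemma \ref{galois}(i).

\emph{Part {\rm(b)}.} Let $\sigma\in\Gal(\Qb/F_\rho)$. The trace field of $\rho$ and $\Qb$ are linearly
disjoint over $F_\rho$. So $\sigma$ extends to an automorphism of $\C$ which fixes all the traces. Then
${}^\sigma\!\rho$ and $\rho$ have the same character. By Corollary \ref{rigid} and (a),
$$\big(\chi(\sigma)^p-1\big)\,\hc_p(\rho/X)=0 .$$
Thus the order of $\hc_p(\rho/X)$ divides $w_p(F_\rho)$.

\emph{Part {\rm(c)}.} Let $\fm\subset A$ be the maximal ideal. The scheme $\mathrm{Spec}\,A$ is flat and
of finite type over $\Z$, so the closed point $\fm$ lies on a horizontal curve. This gives a
homomorphism $s:A\to\cO$, for a suitable $\cO$, sending $\fm$ into the maximal ideal. The group
$\Aut(\C)$ permutes the irreducible components of $\mathrm{Spec}(A\otimes\C)$ transitively. By (a) and
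Corollary \ref{rigid}, the classes of $\rho$ and of $s(\rho)$ have the same order.

The reduction of $s(\rho)$ is trivial. Hence, for every $z\in H_{2p-1}(X,\Z)$, the class $s(\rho)_*z$
maps to zero over $\ov{\mathbb F}_\ell$. Now apply Lemma \ref{torsion} and Lemma \ref{galois}(ii).

\emph{Part {\rm(d)}.} Let $q>1$ be a prime power exactly dividing $w_p(F)$. Let $H\subset(\Z/q)^\times$
be the image of $\Gal(\Qb/F)$; its exponent divides $p$. We construct a group $\Gamma_q$ of order $q$
and a representation $V_q$ of dimension $p$, with traces in $F$, which is free on the unit sphere.

Suppose that $H$ is cyclic of order $d$. Take $\Gamma_q=\Z/q$ with a faithful character $\xi$, and let
$V_q$ be the sum of $p/d$ copies of $\bigoplus_{b\in H}\xi^b$.

Otherwise $q\geq8$ is a power of $2$ and $H=\{\pm1\}\times H'$, where $H'\subset\langle5\rangle$ is
cyclic of order $d\geq2$ dividing $p$. The image of $H'$ modulo $q/2$ has order $d/2$. Take for
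$\Gamma_q$ the generalized quaternion group of order $q$, and let $\xi$ be a faithful character of a
cyclic subgroup of order $q/2$. Let $V_q$ be the sum of $p/d$ copies of
$\bigoplus_b\mathrm{Ind}\,\xi^b$, where $b$ runs over that image. Since
$\mathrm{Ind}\,\xi^{-b}\cong\mathrm{Ind}\,\xi^b$, its character is invariant under $H$.

In both cases the action on $S^{2p-1}$ is free. So the Euler class $c_p(V_q)$ generates
$H^{2p}(\Gamma_q,\Z)\cong\Z/q$. Put $\Gamma=\prod\Gamma_q$ and $V=\bigoplus V_q$. Restriction to the
factors shows that the order of $c_p(V)$ is divisible by $w_p(F)$.

By the Godeaux--Serre construction there is a smooth projective $X$ with $\pi_1(X)=\Gamma$ such that
$H^{2p}(\Gamma,\Z)\to H^{2p}(X,\Z)$ is injective \cite[\S 6]{AH}. The order of $\hc_p(V/X)$ is a multiple
of the order of its Bockstein, and it divides $w_p(F)$ by (b). \qed

\begin{proof}[Proof of Corollary \ref{cor}]
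Part (ii) follows from (b) and \S\ref{patched}. For (i), choose a finitely generated ring $A$ of
definition for $\rho$, and two maximal ideals with different residue characteristics. Their residue
fields are finite. So $\rho$ becomes trivial modulo both ideals on a finite \'etale cover of $U$. Extend
this cover to a branched cover of $\ov X$, and resolve singularities so that the boundary has normal
crossings. The result is again bimeromorphic to a K\"ahler manifold. Apply (c) to the preimage $X'$
of $X$.
\end{proof}

\section{Logarithmic connections with arbitrary residues}\label{residues}

We now prove Theorem \ref{residue}. In this section we allow the smooth divisors $D_i$ to be
disconnected. Residues are normalized so that $(\cO(-D_1),d)$ has residue $1$. Put
$$\Pi(V):=\sum_{j,q}M_{j,q}=\sum_I\sum_{a\in\C^I}\iota_{I*}\Big(\ch(V_{I,a})\prod_{i\in I}\frac{e^{\tau(a_i)D_i}-1}{D_i}\Big),$$
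where the fractions denote power series. For rational residues this is a parabolic Chern character in
the sense of \cite{IS0}. Write $\Pi_q$ for the component of degree $q$. A superscript $\id$ means that
$\tau$ is replaced by the identity of $\C$, and that the class is taken in complex cohomology.

\subsection{Restriction to the strata}
Fix $I$ and $a$. Compactify the normal bundle of $D_I$ as the fibre product $\pi:Y\to D_I$ of the
projective line bundles $\mathbb P(\cO(D_i)|_{D_I}\oplus\cO)$, $i\in I$. In the local connection
matrices of $V$, written in a logarithmic basis of forms, set $z_i=0$ for $i\in I$ in the
coefficients, and regard these $z_i$ as fibre coordinates. This defines an integrable logarithmic
connection on $\pi^*(V|_{D_I})$ which preserves $\pi^*V_{I,a}$.

Its poles lie along the $\pi^{-1}(D_j)$ for $j\notin I$, and along the zero and infinity divisors. On
the $i$-th zero divisor the residue on $\pi^*V_{I,a}$ has the single eigenvalue $a_i$. The restriction
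of $\Pi(\pi^*V_{I,a})$ to the zero section is
$$\Pi(I,a)=e^{\sum_{i\in I}\tau(a_i)D_i}\sum_{I'\cap I=\emptyset}\ \sum_{a'\in\C^{I'}}
\iota_*\Big(\ch(V_{I\cup I',(a,a')})\prod_{j\in I'}\frac{e^{\tau(a'_j)D_j}-1}{D_j}\Big),$$
where $\iota$ is the inclusion of $D_{I\cup I'}$ in $D_I$.

Let $L_{j,q}$ be defined by \eqref{M} with $\Pi_q(I,a)$ in place of $\ch_q(V_{I,a})$. Expand the
exponentials and use $\sum_{m\leq m',\,|m|=j}\prod_i\binom{m'_i}{m_i}=\binom{|m'|}{j}$. This gives
\begin{equation}\label{L}
L_{j,q}=\sum_{s=0}^q\binom{j+s}{j}M_{j+s,q-s},
\end{equation}
and likewise with the superscript $\id$.

\subsection{Eigenvalues in the kernel of $\tau$}

\begin{proposition}\label{kernel}
If all eigenvalues of the residues lie in $\ker\tau$, then $c_q^{\cD}(V)$ and $\ch_q(V)$ vanish in
$H^{2q}_{\cD}(X,\Q(q))$ for $q\geq2$.
\end{proposition}
\begin{proof}
We may assume that $\dim X\geq2$.

\emph{Topological Chern classes.} The residue theorem says that $\Pi^{\id}_1=0$ for every logarithmic
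connection. Hence $\Pi_1^{\id}(I,a)=0$. This expresses the rational class $c_1(V_{I,a})$ as a
combination of rational classes with coefficients in $\ker\tau$. Since $\Q\cap\ker\tau=0$, we get
$c_1(V_{I,a})=0$ in $H^2(D_I,\Q)$.

Thus $M^{\id}_{q-1,1}=0$ and $L^{\id}_{q-1,1}=0$ for $q\geq1$. By \eqref{L}, $M^{\id}_{q,0}=0$. The
residue formula of \cite{Oh}, \cite[Appendix B]{EV} states that $\ch_q(V)=(-1)^qM^{\id}_{q,0}$ in
$H^{2q}(X,\C)$. So all rational Chern classes of $V$ vanish.

\emph{Semistability.} The determinant of a saturated $\nabla$--stable subsheaf has a logarithmic
connection with residues in $\ker\tau$. By the same argument, its first Chern class is rationally
zero. So $(V,\nabla)$ is slope semistable for any polarization.

\emph{Passage to Higgs bundles.} We use two results of Langer. First, a slope semistable integrable
logarithmic connection has a Griffiths transverse filtration whose associated graded is a
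torsion--free, slope semistable logarithmic Higgs sheaf. This is \cite[Theorem 5.5]{La1}, which
extends \cite{Si2}. The Higgs field so obtained is nilpotent.

Second, a slope semistable logarithmic Higgs sheaf with vanishing rational Chern classes is locally
free, and the quotients of a Jordan--H\"older filtration are locally free with vanishing rational
Chern classes. This is \cite[Theorems 2.1 and 2.2]{La2} in characteristic at least the rank. It
follows over $\C$ by spreading out, since semistability is an open condition.

So the class of $V$ in $K_0(X)$ is a sum of classes of stable logarithmic Higgs bundles $G$ with
nilpotent Higgs field and vanishing rational Chern classes.

\emph{Return to flat bundles.} By \cite[Theorem 1.4]{Mo2}, each $G$ comes from a tame harmonic bundle
with trivial parabolic structure, and this harmonic bundle is nilpotent. Its $\lambda$--connections
then extend to a holomorphic vector bundle on $X\times\C$; see \cite[\S4]{Mo1} and
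\cite[Theorem 2.3]{DPS}. The fibre $G_0$ is $G$. For $\lambda\neq0$, the fibre $G_\lambda$ carries an
integrable logarithmic connection with nilpotent residues.

The map $\lambda\mapsto c_q^{\cD}(G_\lambda)$ from $\C$ to the Lie group $H^{2q}_{\cD}(X,\Z(q))$ is
continuous. For $q\geq2$ it sends $\C^\times$ into the countable torsion subgroup, by Corollary
\ref{cor}(ii). Hence it is constant, and $c_q^{\cD}(G)$ is torsion. Finally, the product of two
homologically trivial classes in rational Deligne cohomology is zero. The Whitney formula and Newton's
identities now give both assertions for $V$.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{par}
For every $V$ and every $q\geq2$, the class $\Pi_q(V)$ vanishes in $H^{2q}_{\cD}(X,\Q(q))$.
\end{proposition}
\begin{proof}
\emph{Ramified covers.} Let $m$ be a common denominator of the numbers $\tau(a)$, for all residue
eigenvalues $a$. By Kawamata's lemma \cite{Ka} there is a finite flat cover $f:X'\to X$, with $X'$
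smooth, such that $f^*D_i=mD_i'$ and the $D'_i$ are smooth and cross normally. The eigenvalues of
$f^*V$ are the $ma$. Moreover, on Chern characters of bundles on $D_I$ we have
$f^*\iota_{I*}=m^{|I|}\iota'_{I*}f^*$. It follows that $\Pi(f^*V)=f^*\Pi(V)$. As $f^*$ is rationally
injective, we may assume that all $\tau(a)$ are integers.

\emph{Elementary modifications.} Let $c$ be an eigenvalue along $D_1$, and put $b=\tau(c)$. The bundle
$V'=\ker(V\to V_{\{1\},c})$ is $\nabla$--stable. We claim that $\Pi(V')=\Pi(V)$.

For $1\notin I$ and $a\in\C^I$, put $G=V_{I\cup\{1\},(a,c)}$. On $D_I$, the bundle $V'_{I,a}$ is the
kernel of $V_{I,a}\to G$. On $D_{I\cup\{1\}}$ we use the restriction of the exact sequence
$$0\to V_{\{1\},c}(-D_1)\to V'|_{D_1}\to V|_{D_1}\to V_{\{1\},c}\to0,$$
in which the first term has eigenvalue $c+1$. It shows that, in $K$--theory, the eigenbundles lose $G$
at $(a,c)$ and gain $G(-D_1)$ at $(a,c+1)$. By Riemann--Roch for a divisor, the contribution of $G$ to
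$\Pi(V)-\Pi(V')$ contains the factor
$$\frac{1-e^{-D_1}}{D_1}+\frac{e^{bD_1}-1}{D_1}-e^{-D_1}\,\frac{e^{(b+1)D_1}-1}{D_1}=0 .$$
This proves the claim.

Each modification replaces an eigenvalue $c$ by $c+1$. After finitely many of them, along the various
$D_i$, all $\tau(a)$ are equal to one integer $N$. Then $\Pi(V)=\ch(V)e^{ND}=\ch(V(ND))$. The
eigenvalues of $V(ND)$ lie in $\ker\tau$, so Proposition \ref{kernel} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{residue}]
Apply Proposition \ref{par} to $\pi^*V_{I,a}$ on each component of $Y$. It shows that $\Pi_q(I,a)=0$,
and hence $L_{j,q}=0$, in rational Deligne cohomology for $q\geq2$. By \eqref{L}, the coefficient of
$M_{s,p-s}$ in $\sum_j(-1)^jL_{j,p-j}$ is $\sum_j(-1)^j\binom sj$, which is zero for $s>0$. Therefore
$$\ch_p(V)=M_{0,p}=(-1)^{p-1}\big(L_{p-1,1}-L_{p,0}\big)=(-1)^{p-1}\big(M_{p-1,1}+(p-1)M_{p,0}\big).$$
If the span of the eigenvalues does not contain $1$, choose $\tau$ vanishing on it and apply
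Proposition \ref{kernel}.
\end{proof}

\end{document}
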